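# Convex Bodies with the Same Covariogram

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that two convex bodies in $\mathbb R^n$ which have the same covariogram, and are not translates or reflections of each other, are translates of $P+Q$ and $P-Q$, where $P$ and $Q$ are convex sets of dimension at most $n-2$. Consequently, in every dimension, the covariogram determines each smooth body and each strictly convex body among all convex bodies. For $n\le5$ its only ambiguity, apart from translation, is the reflection of a Cartesian factor. Along the way, a mean-square substitute for stationary phase is obtained for arbitrary convex phases.

## 1. Introduction and statement of the main results

The *covariogram* of a convex body $K\subset\mathbb R^n$, $n\ge 2$, is the function
$$g_K(x)=|K\cap(x+K)|$$
(a convex body is a compact convex set with interior points, and $|\cdot|$ is volume). It does not change when $K$ is translated or reflected in a point. We call $K$ *determined* if every convex body $L$ with $g_L=g_K$ is a translate of $K$ or of $-K$.

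We deal with Matheron's problem [14]: which convex bodies are determined? All planar bodies are, by Averkov and Bianchi [1]. In $\mathbb R^3$ this was proved for polytopes by Bianchi [4], and recently for all bodies by Liu, Lu, Sun and Yang [12]. For $n\ge4$ there are exceptions, since $K_1\times K_2$ and $K_1\times(-K_2)$ have the same covariogram (Bianchi [3]).

Much less is known in these dimensions. Centrally symmetric bodies are determined. So are simplicial polytopes in general position relative to their reflections, and most bodies in the sense of Baire category (Goodey, Schneider and Weil [7]). Bianchi [5] proved uniqueness when *both* bodies have positive Gauss curvature and boundary of class $C^{r(n)}$, where $r(n)\ge8$ grows linearly with $n$. To our knowledge, the case of two $C^2$ bodies of positive curvature has remained open for $n\geq 4$. Averkov and Bianchi [1] asked which four-dimensional polytopes are determined, and whether there are exceptions other than Cartesian products.

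We prove that in every dimension an exception arises by reflecting one of two Minkowski summands, both of codimension at least two. This settles the problem for all smooth bodies and all strictly convex bodies, with no assumption on the competing body. It also leads to the complete list of exceptions in $\mathbb R^4$ and $\mathbb R^5$.

Our argument resembles in outline that of Meyer, Reisner and Schmuckenschläger [15], who read the curvature from the volumes of small caps, and then apply a uniqueness theorem for bodies with given curvature. Two tools let us work without symmetry or smoothness.

The first is an oscillatory, mean-square analogue of their volumic formula for curvature, valid for every convex body. It lets us tell on which side of the real axis the zeros of a Fourier transform mostly lie. For very smooth bodies, Kobayashi [10] showed that this side is decided by the ratio of antipodal curvatures, and this was the basis of [5].

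The second is the factorization of the Fourier transform, familiar from phase retrieval (cf. [2]). The closest earlier work is [12], where this factorization is used to build $L^2$ vector fields and to show, in $\mathbb R^3$, that the odd parts of the two surface area measures agree locally up to sign. We compare these measures by counting zeros instead, and we do not rely on the results of [12].

Section 2 produces Minkowski summands from the factorization. Section 3 contains the mean-square formula. In Section 4 we prove the theorems and add some remarks.

For a non-empty compact convex set $P$ we write $h_P$ for the support function, $w_P(u)=h_P(u)+h_P(-u)$, and
$$P^\perp=\{u\in\mathbb R^n;\ w_P(u)=0\}.$$
This is a subspace of dimension $n-\dim P$. We put $P-Q=P+(-Q)$. The sum $P+Q$ is *direct* if $P$ and $Q$ lie in translates of complementary subspaces. The surface area measure of $K$ on $S^{n-1}$ is $S_K$. It has barycenter $0$ and determines $K$ up to translation (Minkowski's uniqueness theorem, see [16]). Finally,
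$$F_K(\zeta)=\frac1{|K|}\int_Ke^{-i\langle x,\zeta\rangle}dx,\qquad\zeta\in\mathbb C^n .$$
Zeros are always counted with multiplicity.

**Theorem 1.1.** *Let $K$ and $L$ be convex bodies in $\mathbb R^n$ with centroids at $0$ and $g_K=g_L$. Then there are compact convex sets $P,Q$ such that*
$$K=P+Q,\qquad L=P-Q,$$
$$\operatorname{supp}(S_K-S_L)\subset P^\perp,\qquad \operatorname{supp}(S_K-S_{-L})\subset Q^\perp. \tag{1.1}$$
*If $L\ne K$ and $L\neq-K$, then neither $P$ nor $Q$ has a center of symmetry, and both have dimension between $2$ and $n-2$.*

In particular, the known results for $n\le3$ are recovered.

**Theorem 1.2.** *A convex body $K\subset\mathbb R^n$ is determined in each of the following cases:*

*a) $\partial K$ is of class $C^1$;*

*b) every convex subset of $\partial K$ has dimension less than $n/2$ (for instance, $K$ is strictly convex);*

*c) $S_K(E\cap S^{n-1})=0$ for every subspace $E$ of dimension at most $n/2$;*

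*d) $K$ is Minkowski indecomposable.*

**Theorem 1.3.** *Let $n\le5$. Two convex bodies $K,L\subset\mathbb R^n$ have the same covariogram if and only if $K$ is a direct sum $K_1+K_2$ and $L$ is a translate of $K_1-K_2$ (one summand may be a point). Thus $K$ fails to be determined exactly when it is a direct sum of two sets without centers of symmetry.*

The easy half of Theorem 1.3 is the following observation from [3].

**Observation 1.4.** *If a convex body is a direct sum $P+Q$, then $g_{P+Q}=g_{P-Q}$. For arbitrary $P$ and $Q$, the set $P-Q$ is a translate of $P+Q$ exactly when $Q$ has a center of symmetry, and of $-(P+Q)$ exactly when $P$ has one.*

**Proof.** A linear change of variables turns a direct sum into a product, and $g_{P\times Q}(x,y)=g_P(x)g_Q(y)$. The second assertion is the cancellation law for Minkowski addition. ∎

## 2. Minkowski summands from Fourier factors

In this section $K$ and $L$ are as in Theorem 1.1. Then $|K|=|L|$ and
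$$F_K(\zeta)F_K(-\zeta)=F_L(\zeta)F_L(-\zeta). \tag{2.1}$$
Also $w_K=w_L$, because $\operatorname{supp}g_K=K-K$. The first lemma is known (cf. [2] and [12, Lemma 3.1]); we include a short proof.

**Lemma 2.1.** *There are entire functions $\alpha,\beta$ on $\mathbb C^n$ with $\alpha(0)=\beta(0)=1$ and*
$$F_K(\zeta)=\alpha(\zeta)\beta(\zeta),\qquad F_L(\zeta)=\alpha(\zeta)\beta(-\zeta),$$
*such that $V=\log|\alpha|$ and $V'=\log|\beta|$ are invariant under $\zeta\mapsto-\bar\zeta$ and bounded above by $C|\zeta|$.*

**Proof.** We use two classical facts (see [11, Chapter 3]). A non-negative divisor majorized by the divisor of an entire function of order at most one is itself the divisor of such a function (Lelong, Stoll). An entire quotient of two functions of order at most one, or of exponential type, has the same property.

Choose $\beta$ of order at most one whose divisor is the positive part of $\operatorname{div}F_K-\operatorname{div}F_L$. It becomes unique if we require $\beta(0)=1$ and $\nabla\beta(0)=0$. Since $F_K(-\bar\zeta)=\overline{F_K(\zeta)}$, and likewise for $F_L$, uniqueness gives the same symmetry for $\beta$. Put $\alpha=F_K/\beta$.

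By (2.1), the negative part of $\operatorname{div}F_K-\operatorname{div}F_L$ is the divisor of $\beta(-\zeta)$. So $F_L(\zeta)/(\alpha(\zeta)\beta(-\zeta))$ is entire, zero-free and of order at most one. It has value $1$ and gradient $0$ at the origin, hence it is identically $1$.

Let $z_k$ be the zeros of $z\mapsto\beta(z\zeta)$. By Jensen's formula for $F_K$, at most $Cr|\zeta|$ of them lie in $|z|\le r$. Hadamard's theorem gives
$$\log|\beta(\zeta)\beta(-\zeta)|=\sum_k\log|1-z_k^{-2}|\le\int_0^\infty\frac{2C|\zeta|}{1+r^2}\,dr .$$
Therefore $\beta(\zeta)^2=\beta(\zeta)\beta(-\zeta)F_K(\zeta)/F_L(\zeta)$ is of exponential type, and so are $\beta$ and $\alpha$. ∎

We study these factors through their scaling limits, in the manner of [8, Chapter XVI]. For a compactly supported probability measure $\lambda$ on $[1,\infty)$ put
$$V_\lambda(\zeta)=\int \frac{V(R\zeta)}R\,d\lambda(R),$$
and define $V'_\lambda$ in the same way. These functions are plurisubharmonic, vanish at $0$, and are at most $C|\zeta|$.

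Any family of subharmonic functions with the last two properties is relatively compact in $L^1_{\rm loc}$. Moreover, if subharmonic functions $s_j$ converge in $L^1_{\rm loc}$ to a subharmonic function $s$, then
$$\limsup s_j(x_j)\le s(x)\qquad\text{whenever }x_j\to x. \tag{2.2}$$
For both facts see [8, Theorem 4.1.9].

**Lemma 2.2.** *Suppose that $\lambda_j([1,r])\to0$ for every $r$, and that $V_{\lambda_j}\to v$ and $V'_{\lambda_j}\to v'$ in $L^1_{\rm loc}(\mathbb C^n)$, with $v,v'$ plurisubharmonic. If $u_j\to u$ in $\mathbb R^n$, then $V_{\lambda_j}(zu_j)\to v(zu)$ and $V'_{\lambda_j}(zu_j)\to v'(zu)$ in $L^1_{\rm loc}(\mathbb C)$. Furthermore,*
$$v(zu)+v'(zu)=h_K(u\operatorname{Im}z),\qquad v(zu)+v'(-zu)=h_L(u\operatorname{Im}z). \tag{2.3}$$

**Proof.** We have $\log|F_K(\zeta)|\le h_K(\operatorname{Im}\zeta)$, and hence $v+v'\le h_K(\operatorname{Im}\zeta)$. Let $s,s'$ be subharmonic limits of the two restricted sequences along a common subsequence. By (2.2), $s(z)\le v(zu)$ and $s'(z)\le v'(zu)$ almost everywhere, hence everywhere. In particular $s+s'\le h_K(u\operatorname{Im}z)$.

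The convex functions $R^{-1}\log F_K(iRu)$ of $u$ converge to $h_K(u)$ locally uniformly. Thus (2.2), applied in $\mathbb C$, gives $(s+s')(\pm i)\ge h_K(\pm u)$. By the maximum principle, $s+s'=h_K(u\operatorname{Im}z)$ in both open half-planes, and therefore in $\mathbb C$.

This forces $s(z)=v(zu)$ and $s'(z)=v'(zu)$. The convergence and the first identity in (2.3) follow. The same argument, applied to $V(\zeta)$, $V'(-\zeta)$ and $L$, gives the second identity. ∎

Now take the logarithmic means
$$d\lambda_j(R)=\frac{dR}{R\log r_j}\quad\text{on }[1,r_j]. \tag{2.4}$$
We fix, once and for all, a sequence $r_j\to\infty$ for which the limits $v$ and $v'$ exist.

**Proposition 2.3.** *For these limits there are compact convex sets $P,Q$ with*
$$v(zu)=h_P(u\operatorname{Im}z),\qquad v'(zu)=h_Q(u\operatorname{Im}z)\qquad(u\in\mathbb R^n,\ z\in\mathbb C).$$
*They satisfy $K=P+Q$ and $L=P-Q$.*

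**Proof.** The functions $V(R\zeta)/R$, $R>0$, are bounded in $L^1_{\rm loc}$, and a fixed dilation changes (2.4) by $O(1/\log r_j)$ in total variation. Hence $v$ is positively homogeneous of degree one. It is also invariant under $\zeta\mapsto-\bar\zeta$.

By (2.3), $v(zu)$ is harmonic in each open half-plane. By homogeneity it is linear there, and by symmetry it does not depend on $\operatorname{Re}z$. So $v(zu)=k(u\operatorname{Im}z)$, where $k(u)=v(iu)$ is finite and upper semicontinuous. This identity extends to real $z$ by taking means over small discs. Thus $v=0$ on $\mathbb R^n$.

For real $\xi,\eta$, the subharmonic function $z\mapsto v(\xi+z\eta)$ vanishes on the real axis and is at most $C(1+|z|)$. Also
$$\limsup_{y\to\infty}\frac{v(\xi+iy\eta)}y=\limsup_{y\to\infty}v(\xi/y+i\eta)\le k(\eta).$$
The Phragmén–Lindelöf principle yields $v(\xi+i\eta)\le k(\eta)$. Consequently
$$k(u)\le\frac1{2\pi}\int_0^{2\pi}v(iu+e^{i\theta}\eta)\,d\theta\le\frac1{2\pi}\int_0^{2\pi}k(u+\eta\sin\theta)\,d\theta .$$
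It follows that $k$ minus any affine function satisfies the maximum principle on segments. So $k$ is convex, and being homogeneous it is a support function $h_P$. The same applies to $v'$. Finally, take $z=i$ in (2.3). ∎

We translate this into a statement about zeros. Fix a smooth function $0\le\psi\le1$ on $\mathbb C$, supported in the unit disc, with $\psi(0)=1$. Put $c_\psi=\frac1{2\pi}\int_{\mathbb R}\psi(t)\,dt$, so that $0<c_\psi<1$. For $0<\delta<1$ and $R\geq 1$ let
$$\nu_{R,\delta}(u)=\frac1{\delta R}\sum_{z:\ \alpha(zu)=0}\psi\Big(\frac{z-R}{\delta R}\Big),\qquad u\in\mathbb R^n .$$
By Hurwitz's theorem this is a continuous function of $(R,u)$.

**Corollary 2.4.** *Fix $\delta$ and a compact set $E\subset\mathbb R^n\setminus\{0\}$.*

*a) Every sequence $R_j\to\infty$ has a subsequence along which $\nu_{R_j,\delta}$ converges uniformly on $E$.*

*b) For all large $R$ we have $\nu_{R,\delta}\le w_K$ on $E$.*

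*c) For the measures (2.4), $\int\nu_{R,\delta}\,d\lambda_j(R)\to c_\psi w_P$ uniformly on $E$.*

*The same holds with $\beta,Q$ in place of $\alpha,P$.*

**Proof.** For any $\lambda$, the number $\int\nu_{R,\delta}(u)\,d\lambda(R)$ is the value of the distribution $\frac1{2\pi}\nabla_z^2V_\lambda(zu)$ on the test function $\delta^{-1}\psi((z-1)/\delta)$. In the situation of Lemma 2.2, these numbers converge along every sequence $u_j\to u$ to a limit depending only on $u$. Hence they converge uniformly on $E$.

Point masses give a). The Laplacian of $h_P(u\operatorname{Im}z)$ is $w_P(u)$ times length measure on the real axis, which gives c). Likewise, by (2.3), the sum of the counting functions for $\alpha$ and $\beta$ tends uniformly to $c_\psi w_K$. This gives b). ∎

## 3. A mean-square volumic formula for curvature

The result of this section does not involve covariograms and may be of independent interest. Let $\Omega\subset\mathbb R^d$ be a non-empty bounded open convex set, and let $\varphi$ be a bounded convex function on $\Omega$. For $p\in\mathbb R^d$ put
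$$\varphi^*(p)=\sup_{x\in\Omega}\big(\langle p,x\rangle-\varphi(x)\big),\qquad \Delta(x,p)=\varphi(x)-\langle p,x\rangle+\varphi^*(p),$$
$$I(t,p)=\int_\Omega e^{it\Delta(x,p)}dx .$$
Thus $\Delta\ge0$ is the height of the graph above its supporting hyperplane of slope $p$. Let $m_\varphi$ be the image of Lebesgue measure on $\Omega$ under $\nabla\varphi$.

**Theorem 3.1.** *a) For real $t\ne0$, the measure $(|t|/2\pi)^d|I(t,p)|^2dp$ has mass $|\Omega|$. As $t\to\infty$ it converges weakly to $m_\varphi$.*

*b) There is a function $\omega$, depending only on $d$, with $\omega(s)\to0$ as $s\to0$, such that for $R>0$ and $R/2\le t\le2R$,*
$$R^{d/2}\,\|I(t,\cdot)-I(R,\cdot)\|_{L^2(\mathbb R^d)}\le\omega(|t/R-1|)\,|\Omega|^{1/2}.$$

**Remark.** The function $I(\cdot,p)$ is determined by the volumes of the caps cut from the epigraph by hyperplanes of slope $p$. Suppose that the supporting hyperplane touches at a point where $\varphi$ has a positive definite Hessian. Then the cap formula of Leichtweiss, on which [15, Section 3] is based, gives $(t/2\pi)^dI(it,p)^2\to1/\det D^2\varphi$. Theorem 3.1 replaces this pointwise statement at imaginary frequencies by a mean-square statement at real ones.

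**Proof.** *a)* Put $\Psi_t=e^{it\varphi}1_\Omega$. Then
$$I(t,p)=e^{it\varphi^*(p)}\widehat{\Psi_t}(tp), \tag{3.1}$$
where $\widehat f(\xi)=\int f(x)e^{-i\langle x,\xi\rangle}dx$. By Plancherel's theorem,
$$\Big(\frac{|t|}{2\pi}\Big)^d\int e^{i\langle p,e\rangle}|I(t,p)|^2dp=\int_{\Omega\cap(\Omega-e/t)}e^{it(\varphi(x+e/t)-\varphi(x))}dx .$$
The right side equals $|\Omega|$ for $e=0$, and it tends to $\int e^{i\langle p,e\rangle}dm_\varphi(p)$. Lévy's continuity theorem completes the proof of a).

*b)* Replacing $\varphi$ by $R\varphi$ and rescaling $p$, we may assume $R=1$. Below, $c$ and $C$ are positive constants depending only on $d$.

*Step 1: ellipsoids adapted to the caps.* Let
$$\Lambda(p)=\log\int_\Omega e^{\langle p,x\rangle-\varphi(x)}dx,\qquad Z(p)=\int_\Omega e^{-\Delta(x,p)}dx .$$
The probability density $e^{-\Delta(\cdot,p)}/Z(p)$ on $\Omega$ has barycenter $\nabla\Lambda(p)$ and covariance matrix $D^2\Lambda(p)$. The map $\nabla\Lambda$ is a diffeomorphism of $\mathbb R^d$ onto $\Omega$. (For this use of the logarithmic Laplace transform see Klartag [9], and for (3.5) below see Bubeck and Eldan [6].) For $y\in\Omega$ write
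$$p_y=(\nabla\Lambda)^{-1}(y),\qquad H_y=D^2\Lambda(p_y),\qquad T_y=H_y^{1/2}.$$

A log-concave probability density $\rho$ with barycenter $0$ and identity covariance satisfies $\rho\le C$ everywhere and $\rho(z)\ge c$ for $|z|\le c$ [13, Theorem 5.14]. It also satisfies $\rho(z)\le Ce^{-c|z|}$. Indeed, the convex set $\{\rho\ge c/2\}$ contains a fixed ball and has bounded volume, so it has bounded diameter. Log-concavity then gives the decay.

We apply these facts to $\rho(z)=(\det T_y)\,e^{-\Delta(y+T_yz,p_y)}/Z(p_y)$. Its supremum is $\det T_y/Z(p_y)$, so this ratio lies between $c$ and $C$. Therefore
$$\int_{\mathbb R^d}Z(p)^2dp\le C\int_{\mathbb R^d}\det D^2\Lambda(p)\,dp=C|\Omega|, \tag{3.2}$$
$$|T_y^{-1}(x-y)|\le C(1+\Delta(x,p_y))\qquad(x\in\Omega). \tag{3.3}$$
A bounded convex function on a ball is Lipschitz on the concentric ball of half the radius. So for $|z|\le c$ we also have
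$$y+T_yz\in\Omega,\qquad\Delta(y,p_y)\le C,\qquad|\Delta(y+T_yz,p_y)-\Delta(y,p_y)|\le C|z|. \tag{3.4}$$

Next we claim that
$$e^{-C|z|}H_y\le H_{y+T_yz}\le e^{C|z|}H_y\qquad(|z|\le c). \tag{3.5}$$
The third derivatives of $\Lambda$ are third central moments. By the decay of $\rho$,
$$|D^3\Lambda(p_x)[e,e,e']|\le C|T_xe|^2|T_xe'|.$$
Put $H(s)=H_{y+sT_yz}$ and $r(s)=|H(s)^{-1/2}T_yz|$ for $0\le s\le1$. The derivative of $x\mapsto p_x$ is $H_x^{-1}$, so we get $-CrH\le H'\le CrH$, and hence $|r'|\le Cr^2$. If $r(0)=|z|$ is small, then $r\le2|z|$ on $[0,1]$, and (3.5) follows.

*Step 2: an improvement of (3.3) for most $y$.* For $A\ge1$, let $b_A(y)$ and $H_{A,y}$ be the barycenter and covariance of the density proportional to $e^{-\Delta(\cdot,p_y)/A}$. The smooth map $b_A:\Omega\to\Omega$ has derivative $A^{-1}H_{A,y}H_y^{-1}$, so its divergence is positive.

We may assume $0\in\Omega$. For $0<s<1$, with $N$ the outer unit normal,
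$$\int_{s\Omega}\operatorname{div}b_A=\int_{\partial(s\Omega)}\langle b_A,N\rangle\le\int_{\partial(s\Omega)}h_{\overline\Omega}(N)=s^{d-1}d\,|\Omega| .$$
Hence $\int_\Omega\operatorname{tr}(H_{A,y}H_y^{-1})\,dy\le dA|\Omega|$. For $M\ge1$ let
$$\Omega_M=\{y\in\Omega;\ \operatorname{tr}(H_{A,y}H_y^{-1})\le MA^{3/2}\ \text{ for }A=1,2,4,\dots\}.$$
By Markov's inequality, $|\Omega\setminus\Omega_M|\le C|\Omega|/M$.

Let $y\in\Omega_M$ and $x\in\Omega$. Let $A$ be the least power of two with $A\ge1+\Delta(x,p_y)$. Apply (3.3) for the function $\varphi/A$ and the slope $p_y/A$, both at $x$ and at $y$. Since $\Delta(y,p_y)\le C$, this gives $|H_{A,y}^{-1/2}(x-y)|\le C$. Also $\|T_y^{-1}H_{A,y}^{1/2}\|^2\le MA^{3/2}$. Thus
$$|T_y^{-1}(x-y)|\le C\sqrt M\,(1+\Delta(x,p_y))^{3/4}.$$
For every $q\in\mathbb R^d$,
$$\Delta(y,q)=\Delta(y,p_y)+\sup_{x\in\Omega}\big(\langle q-p_y,x-y\rangle-\Delta(x,p_y)\big).$$
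Since $\sup_{s\ge0}\big(a(1+s)^{3/4}-s\big)\le1+a^4$ for $a\geq0$, we conclude that
$$1+\Delta(y,q)\le C_M\big(1+|T_y(q-p_y)|\big)^4\qquad(y\in\Omega_M,\ q\in\mathbb R^d). \tag{3.6}$$

*Step 3: approximation by wave packets.* Fix a smooth radial probability density $\theta$ supported in the unit ball. For small $\varepsilon>0$ put
$$\theta_y(x)=\frac{\theta(\varepsilon^{-1}T_y^{-1}x)}{\varepsilon^d\det T_y}.$$
Let $x,y\in\Omega$, and suppose that $\theta_y(x-y)$ or $\theta_x(x-y)$ is non-zero. By (3.5), $|T_x^{-1}(x-y)|\le2\varepsilon$ and, $\theta$ being radial,
$$|\theta_y(x-y)-\theta_x(x-y)|\le \frac{C\varepsilon}{\varepsilon^d\det T_x}.$$
Integrating in $y$ we obtain $\int_\Omega\theta_y(x-y)\,dy=1+O(\varepsilon)$ for every $x\in\Omega$.

For $1/2\le t\le2$ define
$$\Psi^0_t(x)=\int_{\Omega_M}e^{it(\varphi(y)+\langle p_y,x-y\rangle)}\theta_y(x-y)\,dy .$$
By (3.4), this function vanishes outside $\Omega$, and the phase differs from $t\varphi(x)$ by $O(\varepsilon)$ wherever the integrand is non-zero. So on $\Omega$,
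$$|\Psi_t(x)-\Psi^0_t(x)|\le C\varepsilon+\int_{\Omega\setminus\Omega_M}\theta_y(x-y)\,dy .$$
The last term is at most $2$, and its integral in $x$ is $|\Omega\setminus\Omega_M|$. Therefore
$$\|\Psi_t-\Psi^0_t\|_2\le C(\varepsilon+M^{-1/2})|\Omega|^{1/2}. \tag{3.7}$$

Replacing $\Psi_t$ by $\Psi^0_t$ in (3.1), we obtain the function
$$I^0(t,q)=\int_{\Omega_M}e^{it\Delta(y,q)}\,\widehat\theta\big(\varepsilon tT_y(q-p_y)\big)\,dy .$$
Since $\widehat\theta$ is a Schwartz function, (3.6) gives
$$|\partial_tI^0(t,q)|\le C_{\varepsilon,M}\int_\Omega(1+\Delta(y,q))^{-d-1}dy\le C'_{\varepsilon,M}Z(q).$$
For the last inequality, apply a homothety of ratio $1/s$ about a point where $\Delta(\cdot,q)<1$. It shows that $|\{\Delta<s\}|\le s^d|\{\Delta<2\}|\le e^2s^dZ(q)$ for $s\ge1$.

By (3.2), (3.7) and Plancherel's theorem,
$$\|I(t,\cdot)-I(1,\cdot)\|_2\le\Big(C(\varepsilon+M^{-1/2})+C''_{\varepsilon,M}|t-1|\Big)|\Omega|^{1/2}.$$
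The constants do not depend on $\Omega$ or $\varphi$. Taking the infimum over $\varepsilon$ and $M$ proves b). ∎

## 4. Proofs of the main theorems

We need one more lemma, in one complex variable. Let $\Pi_\ell(t)=\ell/(\pi(t^2+\ell^2))$ be the Poisson kernel.

**Lemma 4.1.** *Given $\gamma,\sigma>0$, there are $\eta_0,C_0>0$ with the following property. Let $0<w\le\sigma$ and $|b|+\gamma\le|a|\le1$. Let $r$ be an entire function such that $|r(z)|e^{\sigma\min(\operatorname{Im}z,0)}$ is bounded. Suppose that, for some real $R$ and some $\ell\ge1$,*
$$\int|r(t)|\,\Pi_\ell(t-R)\,dt\le\eta\le\eta_0 .$$
*Then $a-be^{iwz}+r(z)$ has at most $C_0\eta\ell$ zeros in the half-disc $\{|z-R|\le\ell,\ \operatorname{Im}z\ge0\}$.*

**Proof.** Choose $0<c\le1$ with $e^{\sigma c}\le1+\gamma/2$. In the half-plane $\Sigma=\{\operatorname{Im}z\ge-c\}$ we have $|a-be^{iwz}|\ge\gamma/2$. So $h=r/(a-be^{iwz})$ is bounded and analytic there.

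The function $e^{-i\sigma z}r(z)$ is bounded in the lower half-plane, whence $|r(t-ic)|\le e^{\sigma c}(\Pi_c*|r|)(t)$. Since $\Pi_c*\Pi_{\ell+c}=\Pi_{\ell+2c}\le3\Pi_\ell$, we get
$$\int|h(t-ic)|\,\Pi_{\ell+c}(t-R)\,dt\le C_1\eta,\qquad C_1=6e^{\sigma c}/\gamma .$$
The measure here is the harmonic measure of $\Sigma$ at $z_0=R+i\ell$. In particular $|h(z_0)|\le C_1\eta\le1/2$, if we take $\eta_0=1/(2C_1)$.

The Poisson–Jensen inequality for $1+h$, with zeros $z_k\in\Sigma$, now gives
$$\sum_k\frac12\log\Big(1+\frac{4(\ell+c)(\operatorname{Im}z_k+c)}{|z_k-z_0|^2}\Big)\le C_1\eta-\log|1+h(z_0)|\le3C_1\eta .$$
Each zero in the half-disc contributes at least $\frac12\log(1+c/\ell)\ge c/(4\ell)$. ∎

**Proof of Theorem 1.1.** Take $P$ and $Q$ from Proposition 2.3. We first prove that $w_P=0$ on the support of $S_K-S_L$.

*Step 1: a two-term approximation.* Choose any orthonormal coordinates, and put $d=n-1$. For each of the four bodies $B=K,-K,L,-L$, let $\varphi_B$ be the convex function describing the lower boundary of $B$ over the interior of its projection on $\mathbb R^d$. Let $I_B$ and $m_B$ be the corresponding objects of Section 3.

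For $p\in\mathbb R^d$ we write $u=(p,-1)$ and $w=w_K(u)$, and we regard functions of $u$ as functions of $p$. On the open lower hemisphere, $S_B$ is the image of $|u|\,dm_B(p)$ under $p\mapsto u/|u|$. As the coordinates are arbitrary, it suffices to show that
$$\int\chi\,w_P\,d(m_K-m_L)=0 \tag{4.1}$$
for every continuous $\chi$ with compact support $E\subset\mathbb R^d$. Fix such a $\chi$.

We have $\varphi_B^*(p)=h_B(u)$, and the upper boundary of $B$ is the graph of $-\varphi_{-B}(-x)$. Integration in the last coordinate gives
$$-iz|B|\,e^{izh_B(u)}F_B(zu)=I_B(z,p)-e^{iwz}I_{-B}(-z,p). \tag{4.2}$$
For $R\ge1$, let $f_B(z,p)$ be the function (4.2) multiplied by $R^{d/2}k_R(z)$, where
$$k_R(z)=\Big(\frac{1-e^{i\pi z/R}}2\Big)^d .$$
Then $|f_K|=|f_L|$ for real $z$. Put $a_B(p)=R^{d/2}I_B(R,p)$, and define $r_B$ by
$$f_B(z,p)=a_B-\overline{a_{-B}}\,e^{iwz}+r_B(z,p).$$
For fixed $p$, the function $r_B$ is an integral of exponentials $e^{isz}$, $0\le s\le w+d\pi$, against a finite measure. So for $p\in E$ it satisfies the growth condition of Lemma 4.1, with $\sigma$ depending only on $K$ and $E$.

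For real $t$ we have $|k_R(t)|\le(\pi|t|/2R)^{d/2}$, and $k_R(t)\to1$ as $t/R\to1$. By Theorem 3.1, $\|r_B(t,\cdot)\|_2$ is therefore bounded uniformly in $t$ and $R$, and it tends to $0$ as $t/R\to1$, uniformly in $R$. Put
$$N(p)^2=\sum_B|a_B(p)|^2,\qquad e(p)^2=\sum_B\int|r_B(t,p)|^2\,\Pi_{\delta R}(t-R)\,dt .$$
Then
$$\int N^2dp\le C,\qquad\int e^2dp\le\omega_1(\delta), \tag{4.3}$$
where $C$ and $\omega_1$ do not depend on $R$, and $\omega_1(\delta)\to0$ as $\delta\to0$. Finally, let $D_R=|a_K|^2-|a_L|^2$. Then $|D_R|\le N^2$, and by Theorem 3.1 a),
$$(2\pi)^{-d}D_R\,dp\longrightarrow m_K-m_L\quad\text{weakly as }R\to\infty. \tag{4.4}$$

*Step 2: where $D_R$ is large, $\alpha$ has few zeros.* Let $0<\gamma<1$, and let $\eta>0$ be small in terms of $\gamma$ and $\sigma$. We claim that for large $\delta R$ and every $p\in E$,
$$|D_R|>\gamma N^2\ \text{ and }\ e\le\eta N\quad\Longrightarrow\quad\nu_{R,\delta}\le C_\gamma\eta . \tag{4.5}$$
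Dividing the four functions $f_B(\cdot,p)$ by $N(p)$, we may assume $N=1$. Since $|f_K|=|f_L|$ on the real axis,
$$\int\Big|\,|a_K-\overline{a_{-K}}e^{iwt}|^2-|a_L-\overline{a_{-L}}e^{iwt}|^2\Big|\,\Pi_{\delta R}(t-R)\,dt\le8\eta .$$
The image of $\Pi_{\delta R}(t-R)\,dt$ under $t\mapsto e^{iwt}$ is the harmonic measure of the unit disc at a point of modulus $e^{-w\delta R}$. For large $\delta R$ it is at least half of normalized arc length. Comparing Fourier coefficients, we obtain
$$|a_K|^2+|a_{-K}|^2=|a_L|^2+|a_{-L}|^2+O(\eta),\qquad|a_Ka_{-K}|=|a_La_{-L}|+O(\eta).$$
These relations imply
$$(|a_K|^2-|a_L|^2)(|a_K|^2-|a_{-L}|^2)=O(\eta).$$
The first factor is $D_R$. Hence $|a_{-L}|^2=|a_K|^2+O(\eta/\gamma)$, and then $|a_{-K}|^2=|a_L|^2+O(\eta/\gamma)$.

Suppose that $D_R>\gamma$; the other case follows by interchanging $K$ and $L$. For small $\eta$ we get
$$|a_K|-|a_{-K}|\ge\gamma/4,\qquad|a_{-L}|-|a_L|\ge\gamma/4 .$$
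By Lemma 4.1 with $\ell=\delta R$, each of $F_K(zu)$ and $F_{-L}(zu)$ has at most $C_0\eta\delta R$ zeros in the closed upper half of the disc $|z-R|\le\delta R$. Since $F_L(zu)=\overline{F_{-L}(\bar zu)}$, the same bound holds for $F_L(zu)$ in the closed lower half. The function $\alpha$ divides both $F_K$ and $F_L$. Thus $\alpha(zu)$ has at most $2C_0\eta\delta R$ zeros in the whole disc, which proves (4.5).

*Step 3: passage to the limit.* Split $E$ into the set where $|D_R|\le\gamma N^2$, the set where $e>\eta N$, and the rest. By (4.3), (4.5) and Corollary 2.4 b),
$$\limsup_{R\to\infty}\int_E|D_R|\,\nu_{R,\delta}\,dp\le C\big(\gamma+\eta^{-2}\omega_1(\delta)+C_\gamma\eta\big).$$
Given $\varepsilon>0$, choose first $\gamma$, then $\eta$, and then $\delta$ so that the right side is less than $\varepsilon$.

Keep this $\delta$ fixed. The measures in (4.4) have bounded total variation. By Corollary 2.4 a), we may therefore test (4.4) against the varying functions $\chi\nu_{R,\delta}$. This gives
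$$\limsup_{R\to\infty}\Big|\int\chi\,\nu_{R,\delta}\,d(m_K-m_L)\Big|\le\varepsilon\|\chi\|_\infty .$$
Averaging with respect to (2.4) and using Corollary 2.4 c), we find
$$c_\psi\Big|\int\chi\,w_P\,d(m_K-m_L)\Big|\le\varepsilon\|\chi\|_\infty .$$
This proves (4.1), and with it the first inclusion in (1.1). The function $\beta$ divides both $F_K$ and $F_{-L}$. The same argument, with $\beta,Q,-L$ in place of $\alpha,P,L$, proves the second inclusion.

*Step 4: dimensions.* Suppose that $L\ne\pm K$. As the centroids are at $0$, $L$ is not a translate of $\pm K$. By Observation 1.4, neither $P$ nor $Q$ has a center of symmetry, so both have dimension at least $2$.

The right derivative of $g_K(tu)$ at $t=0$, for a unit vector $u$, is minus the $(n-1)$-volume of the projection of $K$ along $u$ ([14]; cf. [15, Lemma 2.1]). By Cauchy's formula, $K$ and $L$ have the same surface area. Thus $S_K-S_L$ has total mass $0$ and barycenter $0$. It is non-zero by Minkowski's uniqueness theorem. Such a measure cannot be carried by a pair of antipodal points. Hence $\dim P^\perp\ge2$, and likewise $\dim Q^\perp\ge2$. ∎

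**Proof of Theorem 1.2.** Suppose that $K$ is not determined, and take $L,P,Q$ as in the last part of Theorem 1.1. The summand $P$ is neither a point nor homothetic to $K$, so d) fails.

Since $K$ has interior points, $P^\perp\cap Q^\perp=\{0\}$ and $\dim P+\dim Q\ge n$. Choose unit vectors $u\in P^\perp$ and $v\in Q^\perp$. Let $x\in P$ maximize $\langle\cdot,v\rangle$ on $P$, and let $y\in Q$ maximize $\langle\cdot,u\rangle$ on $Q$. Both $u$ and $v$ are outer normals of $K$ at $x+y$, so a) fails. The sets $P+y$ and $x+Q$ lie in $\partial K$, so b) fails.

The measures $S_K$ and $S_L$ are different, have the same mass, and agree outside $P^\perp$. Hence $S_K$ gives positive mass to $P^\perp$. Similarly it gives positive mass to $Q^\perp$. One of these subspaces has dimension at most $n/2$, so c) fails. ∎

**Proof of Theorem 1.3.** By Observation 1.4, it suffices to find the direct decomposition when $g_K=g_L$ and $L$ is not a translate of $\pm K$. Theorem 1.1 then shows that $n\ge4$. If $\dim P+\dim Q=n$, the sum $P+Q$ is direct and we are done. This is always so for $n=4$.

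There remains the case $n=5$, $\dim P=\dim Q=3$. After translations and a linear change of variables, we have coordinates $(x,y,s)\in\mathbb R^2\times\mathbb R^2\times\mathbb R$ in which
$$Q=\{(x,0,s);\ x\in Q_0,\ q^-(x)\le s\le q^+(x)\},$$
$$P=\{(0,y,s);\ y\in P_0,\ p^-(y)\le s\le p^+(y)\}.$$
For real $(\xi,\eta,\tau)$ put
$$A^\pm=\int_{Q_0}e^{-i(\langle x,\xi\rangle+\tau q^\pm(x))}dx,\qquad B^\pm=\int_{P_0}e^{-i(\langle y,\eta\rangle+\tau p^\pm(y))}dy .$$
Integration in $s$ gives
$$|\tau\,\widehat{1_{P+Q}}|=|A^+B^+-A^-B^-|,\qquad|\tau\,\widehat{1_{P-Q}}|=|\overline{A^-}B^+-\overline{A^+}B^-| .$$
When we square and subtract, the mixed terms cancel:
$$\tau^2\big(\widehat{g_{P+Q}}-\widehat{g_{P-Q}}\big)=\big(|A^+|^2-|A^-|^2\big)\big(|B^+|^2-|B^-|^2\big). \tag{4.6}$$
Both factors are real-analytic, so one of them vanishes identically. Interchanging $P$ and $Q$ and replacing $L$ by $-L$ if necessary, we may assume $|A^+|\equiv|A^-|$.

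This condition concerns $Q$ alone, which allows us to replace $P$. Let $Y$ be a triangle in the $(y_1,s)$-plane. The computation (4.6), carried out in the space $\mathbb R^4$ with coordinates $(x,y_1,s)$, shows that $g_{Y+Q}=g_{Y-Q}$. Neither $Y$ nor $Q$ has a center of symmetry. By the case $n=4$, the body $Y+Q$ is a direct sum of two sets lying in complementary planes $E$ and $E'$.

Let $\pi,\pi'$ be the associated projections onto $E$ and $E'$. We have
$$Y\subset\pi Y+\pi'Y,\qquad Q\subset\pi Q+\pi'Q,$$
and the sum of the two right sides is $Y+Q$. Comparing support functions, we see that both inclusions are equalities.

A triangle is not a parallelogram, so one of $\pi Y$ and $\pi'Y$ is a point. We may therefore assume that $E$ is the $(y_1,s)$-plane. Both $\pi Q$ and $\pi'Q$ are summands of $Q$, hence parallel to $\{y=0\}$, and their dimensions add up to $3$. It follows that $J=\pi Q$ is a segment parallel to the $s$-axis, and that $K_2=\pi'Q$ is two-dimensional.

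Thus $E'$ lies in $\{y=0\}$ and does not contain the $s$-axis. So $E'$ is complementary to $\{x=0\}$ in $\mathbb R^5$. With $K_1=P+J$, the sum $K=K_1+K_2$ is direct. Since $-J$ is a translate of $J$, the body $L=P-J-K_2$ is a translate of $K_1-K_2$. ∎

**Concluding remarks.** *a)* Theorem 1.3 answers the question of [1] about four-dimensional polytopes, and their question about Cartesian products for $n\le5$. For $n\ge6$ we have not proved that the sum in Theorem 1.1 can be chosen direct. This is all that is missing for a full classification. The identity (4.6) uses the fact that the spans of $P$ and $Q$ meet in a line.

*b)* The bounds on the dimensions of $P$ and $Q$ in Theorem 1.1 cannot be improved, because the product of a triangle and an $(n-2)$-simplex is not determined for $n\geq4$.

*c)* The proof is qualitative. It would be interesting to find the best modulus $\omega$ in Theorem 3.1, and to obtain a stability version of Theorem 1.2.
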